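\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Con}{Conjecture}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\newtheorem*{Con*}{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\A}{\mathcal A}
\newcommand{\Harm}{\mathcal H}
\newcommand{\bd}{\partial\Sigma}

\begin{document}
\title[Stable CMC surfaces in convex bodies]{The Topology of Stable Constant Mean Curvature Surfaces in Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
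We determine the topological types of volume-preserving stable constant mean curvature (CMC) surfaces with free boundary in smooth convex domains of Euclidean three-space. Every such surface is a disc or an annulus, and both types occur in strictly convex bodies. This completes the classification begun by Ros and Vergasta. The proof rests on a stability inequality for quaternion-valued test functions, in which the volume constraint contributes a single term, governed by the harmonic part of the differential of the immersion. As an application, Ros's conjecture that isoperimetric surfaces in convex bodies are discs is reduced to the case of annuli, and its analogue for stable surfaces is disproved.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A surface that divides a container $W\subset\R^3$ into two given volumes with stationary area has constant mean curvature and meets $\partial W$ at a right angle. It is called \emph{stable} if the second variation of area is nonnegative for all volume-preserving variations. Solutions of the isoperimetric problem in $W$ are stable. The purpose of this paper is to find all topological types of stable surfaces when $W$ is convex.

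Let $g$ be the genus of a stable surface and $r$ the number of its boundary components. Ros and Vergasta \cite{RV} proved in 1995 that either $g\le1$ and $r\le3$, or $g\in\{2,3\}$ and $r=1$. Ros \cite{Ros08} later showed, assuming only mean convexity, that either $g=0$ and $r\le4$, or $g=1$ and $r\le2$. Together these results leave five candidates,
\[
(g,r)\in\{(0,1),\ (0,2),\ (0,3),\ (1,1),\ (1,2)\}.
\]
Nunes \cite{Nu} excluded the last three under a pinching condition on the curvature of $\partial W$. In a round ball only flat discs and spherical caps are stable \cite{RV,Nu,WX}. See \cite{ACS} for recent work in curved ambient spaces. Short cylinders between parallel planes are stable annuli \cite{At,Vo}, but to our knowledge discs were the only known examples in strictly convex bodies.

Our first main result (Theorem~\ref{thm:main}) is that in every smooth convex domain a stable immersed surface satisfies
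\begin{equation}\label{eq:main}
g=0\qquad\text{and}\qquad r\le2 .
\end{equation}
The second (Theorem~\ref{thm:annuli}) is that there are smooth strictly convex bodies containing embedded, strictly stable annuli. Thus \eqref{eq:main} is optimal.

The approach bears some resemblance to the work of Heller, Heller and Traizet \cite{HHT} on periodic CMC surfaces. They regard an immersion $f$ as a map into $\mathfrak{su}(2)$, make use of the matrix product, and separate the harmonic part $\psi$ of $df$ from the rest. The classical Minkowski formula for the enclosed volume then survives up to correction terms that vanish with $\psi$. We need none of their formulas, but a similar correction term arises from the volume constraint in the second variation.

More precisely, each harmonic $1$-form $\alpha$ normal to $\bd$ defines a vector field $X_\alpha$, whose components we use as test functions. They change the volume by a vector $P(\alpha)\in\R^3$ that depends only on $\psi$. Requiring $P(\alpha)=0$ costs three linear conditions and yields Ros's bound $b_1(\Sigma)\le3$. Instead, we cancel $P(\alpha)$ by adding the Gauss map $N$ multiplied by a constant \emph{quaternion}. This is always possible if the vector area $\A=\int_\Sigma N$ is nonzero. Convexity absorbs the imaginary part of the resulting cross term, and stability implies
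\begin{equation}\label{eq:intro}
4H^2\int_\Sigma|\alpha|^2+\int_{\bd}(\tr\II)\,|\alpha|^2\ \le\ K(\alpha):=\frac{2\,\langle\A,P(\alpha)\rangle\, m(\alpha)}{|\A|^2}.
\end{equation}
Here $\II$ is the second fundamental form of $\partial W$, and $m$ is a real linear form. The correction term $K$ vanishes on a hyperplane, so one linear condition suffices and $b_1(\Sigma)\le1$.

The use of harmonic forms as test functions goes back to Palmer \cite{Pa} and Ros \cite{Ros06,Ros07,Ros08}; see also \cite{CO}. In particular, Proposition~\ref{pro:ros} below is Ros's computation. The components of $N$, nodal domains and rotational Jacobi fields are standard tools in this subject; compare \cite{RV}. What is new is the quaternionic combination leading to \eqref{eq:intro}, and the examples.

Ros has conjectured that \emph{isoperimetric} surfaces in convex bodies are discs \cite{Ros05}. We do not prove this conjecture. Our results reduce it to the exclusion of annuli, and show that stability alone cannot achieve this last step.

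The paper is organized as follows. Section~\ref{sec:setup} introduces the index form and the harmonic test fields. In Section~\ref{sec:K} we derive \eqref{eq:intro}, which settles the strictly convex case. Section~\ref{sec:convex} treats the borderline cases that arise for general convex domains. Stable annuli are constructed in Section~\ref{sec:annuli}, and Section~\ref{sec:iso} contains the application to the isoperimetric problem. Appendix~\ref{app:body} describes the convex bodies used in Section~\ref{sec:annuli}.

\section{The volume constraint for harmonic vector fields}\label{sec:setup}

\subsection{Free boundary surfaces and the index form}
Let $W\subset\R^3$ be a closed convex domain with smooth boundary, not necessarily bounded. Let $\II\ge0$ be the second fundamental form of $\partial W$. We call $W$ \emph{strictly convex} if $\II>0$.

\begin{Con*}
Throughout, $\Sigma$ is a compact, connected, oriented surface of genus $g$ with $r\ge1$ boundary components. The immersion $f\colon\Sigma\to W$ is smooth up to the boundary, has constant mean curvature $H$, and meets $\partial W$ orthogonally along $f(\bd)\subset\partial W$. Tangent vectors are identified with their images under $df$. Integrals are taken with respect to the induced area and length.
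\end{Con*}

Let $N$ be the unit normal and define the shape operator $S$ by $dN=-df\circ S$. Put $\sigma=\langle S\cdot,\cdot\rangle$, so that $\tr S=2H$, and let $\kappa=\det S$ be the Gauss curvature. Along $\bd$, let $T$ be the unit tangent and $\nu$ the outward conormal, which is also the outward unit normal of $\partial W$. Set
\[
k=\II(T,T),\qquad \ell=\II(T,N),\qquad q=\II(N,N).
\]
Then
\begin{equation}\label{eq:frame}
\partial_T\nu=kT+\ell N,\qquad \partial_\nu N=-\sigma(\nu,\nu)\,\nu-\ell\,T .
\end{equation}
In particular $k$ is the geodesic curvature of $\bd$. Convexity of $W$ enters only through
\begin{equation}\label{eq:convex}
k\ge0,\qquad q\ge0,\qquad \ell^2\le kq .
\end{equation}

With the Jacobi operator $J=\Delta+|S|^2$, the index form of $f$ is (see \cite{RV})
\begin{equation}\label{eq:Q}
\begin{split}
Q(\varphi,\chi)&=\int_\Sigma\bigl(\langle d\varphi,d\chi\rangle-|S|^2\varphi\chi\bigr)-\int_{\bd}q\,\varphi\chi\\
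&=-\int_\Sigma (J\varphi)\,\chi+\int_{\bd}(\partial_\nu\varphi-q\varphi)\,\chi .
\end{split}
\end{equation}
We write $Q(\varphi)=Q(\varphi,\varphi)$. The surface is \emph{stable} if $Q(\varphi)\ge0$ for all $\varphi\in H^1(\Sigma)$ with $\int_\Sigma\varphi=0$. It is \emph{strictly stable} if the inequality is strict for $\varphi\neq0$.

\begin{Lem}\label{lem:null}
Let $f$ be stable. If $\int_\Sigma\varphi=0$ and $Q(\varphi)=0$, then $\varphi$ is smooth, $J\varphi$ is constant, and $\partial_\nu\varphi=q\varphi$ on $\bd$.
\end{Lem}

\begin{proof}
The function $\varphi$ minimizes $Q$ among functions of mean zero. The stated equations are its Euler--Lagrange equations, and smoothness follows from elliptic regularity.
\end{proof}

We identify $\R^3\cong\mathfrak{su}(2)$ with the imaginary quaternions $\Im\Hq$, so that
\[
uv=-\langle u,v\rangle+u\times v\qquad\text{for }u,v\in\Im\Hq .
\]
The inner product on $\Hq$ is $\langle u,v\rangle=\Re(\bar uv)$. We extend $Q$ to $\Hq$-valued functions by summing over the four components. If $f$ is stable, then $Q(Y)\ge0$ for every $Y\colon\Sigma\to\Hq$ with $\int_\Sigma Y=0$.

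Since $H$ is constant, $JN=0$. Moreover $\langle\partial_\nu N,N\rangle=0$. Hence, for every constant $c\in\Hq$,
\begin{equation}\label{eq:QN}
Q(Nc)=-|c|^2\int_{\bd}q,\qquad \int_\Sigma Nc=\A c,\qquad\text{where }\A:=\int_\Sigma N .
\end{equation}

\subsection{Harmonic forms and the harmonic part of $df$}
Consider the space
\[
\Harm=\{\alpha\in\Omega^1(\Sigma,\R)\mid d\alpha=0=d{*\alpha},\ \ \alpha(T)=0\text{ on }\bd\}.
\]
By Hodge theory on manifolds with boundary \cite{Sch}, $\Harm\cong H^1(\Sigma,\bd;\R)$. Therefore
\[
\dim\Harm=b_1(\Sigma)=2g+r-1 .
\]
For $\alpha\in\Harm$, the holomorphic form $\alpha+i{*\alpha}$ extends across $\bd$ by Schwarz reflection. So if $\alpha\ne0$, it has only finitely many zeros on $\bd$.

For any $1$-form $\omega$, let $X_\omega=\langle\omega,df\rangle\colon\Sigma\to\Im\Hq$ be the dual vector field. Let $\psi\in\Harm\otimes\Im\Hq$ be the \emph{harmonic part} of $df$, that is, its $L^2$-orthogonal projection, and put
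\[
P\colon\Harm\to\Im\Hq,\qquad P(\alpha)=\int_\Sigma\langle\alpha,\psi\rangle .
\]

\begin{Lem}\label{lem:mean}
For $\alpha\in\Harm$ we have $\int_\Sigma X_\alpha=P(\alpha)$ and $\int_\Sigma X_{*\alpha}=0$.
\end{Lem}

\begin{proof}
The first identity holds because $df-\psi$ is orthogonal to $\Harm$. For the second, $*\alpha$ is divergence free and $(*\alpha)(\nu)=\pm\alpha(T)=0$. Hence
\[
\int_\Sigma\langle *\alpha,df\rangle=\int_{\bd}f\,(*\alpha)(\nu)=0.\qedhere
\]
\end{proof}

The next identity is due to Ros \cite{Ros07,Ros08}. We include the computation in our conventions.

\begin{Pro}\label{pro:ros}
For every $\alpha\in\Harm$,
\[
Q(X_\alpha)+Q(X_{*\alpha})=-4H^2\int_\Sigma|\alpha|^2-2\int_{\bd}(k+q)|\alpha|^2 .
\]
\end{Pro}

\begin{proof}
Let $\omega$ be closed and coclosed, and let $X=X_\omega$. The Bochner formula gives $\tr\nabla^2X=\kappa X$, and the Codazzi equation gives $\operatorname{div}\sigma=0$. As an $\R^3$-valued function, $X$ therefore satisfies
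\[
\Delta X=\kappa X-S^2X+2\langle\sigma,\nabla\omega\rangle N .
\]
Using $S^2=2HS-\kappa\Id$ and $|S|^2=4H^2-2\kappa$, we obtain
\begin{equation}\label{eq:JX}
\langle JX,X\rangle=4H^2|X|^2-2H\sigma(X,X).
\end{equation}
The fields $X_\alpha$ and $X_{*\alpha}$ are orthogonal and have length $|\alpha|$. So the sum of \eqref{eq:JX} for $\omega=\alpha$ and $\omega=*\alpha$ equals $8H^2|\alpha|^2-4H^2|\alpha|^2=4H^2|\alpha|^2$.

On $\bd$, both fields satisfy $\langle\partial_\nu X,X\rangle=\frac12\partial_\nu|\alpha|^2$. Since $\alpha$ is coclosed, $\alpha(T)=0$ and $\nabla_TT=-k\nu$, we have
\[
(\nabla_\nu\alpha)(\nu)=-(\nabla_T\alpha)(T)=\alpha(\nabla_TT)=-k\,\alpha(\nu).
\]
Thus $\frac12\partial_\nu|\alpha|^2=-k|\alpha|^2$, and the claim follows from \eqref{eq:Q}.
\end{proof}

\section{Derivation of the stability inequality}\label{sec:K}

\subsection{Definition of the correction term $K$}
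On $\Harm$ we define a linear form and a quadratic form by
\[
m(\alpha)=\int_{\bd}\sigma(\nu,\nu)\,\alpha(\nu),\qquad
E(\alpha)=4H^2\int_\Sigma|\alpha|^2+\int_{\bd}(k+q)|\alpha|^2 .
\]
If $\A\ne0$, then $\A$ is invertible in $\Hq$, and we set
\begin{equation}\label{eq:c}
c(\alpha)=-\A^{-1}P(\alpha)=\frac{-\langle\A,P(\alpha)\rangle+\A\times P(\alpha)}{|\A|^2}.
\end{equation}
By Lemma~\ref{lem:mean} and \eqref{eq:QN}, the function
\[
Y_\alpha=X_\alpha+N\,c(\alpha)\colon\Sigma\to\Hq
\]
has mean zero. The correction term of the introduction is
\[
K(\alpha)=-2\,m(\alpha)\Re c(\alpha)=\frac{2\,\langle\A,P(\alpha)\rangle\,m(\alpha)}{|\A|^2}.
\]

\subsection{The inequality}

\begin{The}\label{thm:K}
Assume that $\A\neq0$. Then, for every $\alpha\in\Harm$,
\[
Q(Y_\alpha)+Q(X_{*\alpha})\le K(\alpha)-E(\alpha).
\]
In particular, if $f$ is stable, then $E\le K$ on $\Harm$.
\end{The}

\begin{proof}
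Write $c=c(\alpha)$, $X=X_\alpha$ and $a=\alpha(\nu)$. On $\bd$ we have $X=a\nu$ and $|\alpha|=|a|$. By \eqref{eq:frame},
\[
V:=\partial_\nu N-qN=-\sigma(\nu,\nu)\,\nu-\ell\,T-qN .
\]
Since $J(Nc)=0$, formula \eqref{eq:Q} gives
\[
Q(Nc,X)=\int_{\bd}\langle Vc,X\rangle=\int_{\bd}\langle c,\bar VX\rangle .
\]
The quaternion $\bar VX=\langle V,X\rangle-V\times X$ has real part $-a\,\sigma(\nu,\nu)$. Its imaginary part does not involve $\sigma(\nu,\nu)$, and \eqref{eq:convex} yields
\[
|V\times X|^2=a^2(\ell^2+q^2)\le a^2q\,(k+q).
\]
Consequently,
\begin{equation}\label{eq:cross}
\begin{split}
2\,Q(Nc,X)&\le-2\,m(\alpha)\Re c+2\int_{\bd}|c|\,|a|\sqrt{q(k+q)}\\
&\le K(\alpha)+|c|^2\int_{\bd}q+\int_{\bd}(k+q)|\alpha|^2 .
\end{split}
\end{equation}
Now expand
\[
Q(Y_\alpha)+Q(X_{*\alpha})=Q(X_\alpha)+Q(X_{*\alpha})+Q(Nc)+2\,Q(Nc,X),
\]
and insert Proposition~\ref{pro:ros}, \eqref{eq:QN} and \eqref{eq:cross}. The terms containing $|c|^2$ cancel, which proves the inequality. The last statement follows because $Y_\alpha$ and $X_{*\alpha}$ have mean zero.
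\end{proof}

\begin{Cor}\label{cor:strict}
If $W$ is strictly convex and $f$ is stable, then $\A\ne0$ and $b_1(\Sigma)\le1$.
\end{Cor}

\begin{proof}
By \eqref{eq:QN} we have $Q(N)<0$, so $N$ cannot have mean zero. If $\dim\Harm\ge2$, choose $\alpha\neq0$ with $m(\alpha)=0$. Then $K(\alpha)=0<E(\alpha)$, contradicting Theorem~\ref{thm:K}.
\end{proof}

\section{The classification in convex domains}\label{sec:convex}

Strict convexity was used twice in Corollary~\ref{cor:strict}: to show that $E$ is positive definite, and to show that $\A\neq0$. The next two lemmas remove this assumption. For $e\in\R^3$ we write $N_e=\langle N,e\rangle$.

\begin{Lem}\label{lem:Epos}
If $f$ is stable, then $E(\alpha)>0$ for all $\alpha\in\Harm\setminus\{0\}$.
\end{Lem}

\begin{proof}
Otherwise $H=0$ and, since $\alpha$ has only finitely many zeros on $\bd$, also $k=\ell=q=0$ along $\bd$. By \eqref{eq:frame}, $\nu$ is then a constant vector $\nu_i$ on each boundary component $\Gamma_i$, and
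\[
\partial_TT=\sigma(T,T)\,N,\qquad\partial_\nu N=\sigma(T,T)\,\nu_i .
\]
Hence, for every $e\in\R^3$,
\[
Q(N_e)=\sum_i\langle\nu_i,e\rangle\int_{\Gamma_i}\sigma(T,T)N_e
=\sum_i\langle\nu_i,e\rangle\int_{\Gamma_i}\partial_T\langle T,e\rangle=0 .
\]
If $e\perp\A$, then $N_e$ has mean zero, and Lemma~\ref{lem:null} gives $\sigma(T,T)\langle\nu_i,e\rangle=0$ on $\Gamma_i$. As $f(\Gamma_i)$ is a closed curve, $\sigma(T,T)$ does not vanish identically on $\Gamma_i$. So $\langle\nu_i,e\rangle=0$ for all $i$. The harmonic function $\langle f,e\rangle$ thus has zero normal derivative and is constant. This holds for two independent vectors $e$, which is impossible for an immersion.
\end{proof}

\begin{Lem}\label{lem:Azero}
If $f$ is stable and $\A=0$, then $\chi(\Sigma)\ge0$.
\end{Lem}

\begin{proof}
Suppose that $\chi(\Sigma)<0$. By the Gauss--Bonnet theorem,
\begin{equation}\label{eq:GB}
\int_\Sigma\kappa=2\pi\chi(\Sigma)-\int_{\bd}k<0 .
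\end{equation}
Every $N_e$ has mean zero. So \eqref{eq:QN} forces $q=0$ on $\bd$ and $Q(N_e)=0$ for all $e$. Lemma~\ref{lem:null} gives $\partial_\nu N=0$, that is,
\begin{equation}\label{eq:Sbd}
S\nu=0,\qquad ST=2H\,T\qquad\text{on }\bd .
\end{equation}
If $H=0$, the holomorphic Hopf differential vanishes on $\bd$, hence everywhere, which contradicts \eqref{eq:GB}. Thus $H\ne0$.

\medskip\noindent
\emph{Case 1: $r\le2$.} By \eqref{eq:Sbd}, the map $f+\frac1{2H}N$ is a constant $z_i$ on each boundary component $\Gamma_i$. Choose the origin and a unit vector $e$ so that the (at most two) points $z_i$ lie on the axis $\R e$. The Jacobi field
\[
R=\langle e\times f,N\rangle
\]
vanishes on $\bd$, because $N=2H(z_i-f)$ there. In particular $Q(R)=0$.

On $\Gamma_i$ the distance $|f-z_i|$ is constant, so $|f|^2$ is an affine function of $\langle f,e\rangle$. Since $e\times x=-\operatorname{curl}(\frac12|x|^2e)$, Stokes' theorem gives
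\[
\int_\Sigma R=\pm\tfrac12\int_{\bd}|f|^2\,d\langle f,e\rangle=0 .
\]
By Lemma~\ref{lem:null}, $0=\partial_\nu R=\pm\langle e,T\rangle$ on $\bd$. Each $f(\Gamma_i)$ is therefore a circle about the axis, and $R\equiv0$ by unique continuation. So $e\times f$ is a Killing field on $\Sigma$, nonzero and tangent to the boundary along $\bd$. Its zeros are isolated and have index $+1$. Hence $\chi(\Sigma)\ge0$, a contradiction.

\medskip\noindent
\emph{Case 2: $r\ge3$.} The map $P$ is injective. Indeed, a nonzero $\alpha\in\ker P$ would give the mean zero fields $X_\alpha$ and $X_{*\alpha}$ with $Q(X_\alpha)+Q(X_{*\alpha})\le-E(\alpha)<0$, by Proposition~\ref{pro:ros} and Lemma~\ref{lem:Epos}. Hence $2g+r-1\le3$, and so $g=0$.

By \eqref{eq:Sbd}, the boundary consists of lines of curvature without umbilics. As $\chi(\Sigma)\ne0$, there is an interior umbilic, at which $\kappa=H^2>0$. Together with \eqref{eq:GB}, this gives an interior point $p$ with $\kappa(p)=0$. Let $e$ be a unit tangent vector at $p$ with $Se=0$. Then $N_e$ and $dN_e$ vanish at $p$. Moreover $N_e\not\equiv0$, since $\kappa\not\equiv0$.

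Near $p$, the nodal set of $N_e$ cuts $\Sigma$ into at least four sectors of alternating sign \cite{Ch}. Consider four consecutive sectors. If the first and third lie in the same nodal domain, there is a simple closed curve through $p$ which otherwise stays in that domain. As $g=0$, this curve separates the second sector from the fourth. So $N_e$ has at least three nodal domains $D_1,D_2,D_3$.

The functions $\varphi_j=N_e\mathbf 1_{D_j}$ belong to $H^1(\Sigma)$, have disjoint supports up to the nodal set, and satisfy $Q(\varphi_j)=Q(N_e,\varphi_j)=0$. Some nontrivial combination $\varphi$ of $\varphi_1$ and $\varphi_2$ has mean zero, and $Q(\varphi)=0$. By Lemma~\ref{lem:null}, $J\varphi$ is constant. Since $\varphi$ vanishes on $D_3$, this constant is zero, and $\varphi\equiv0$ by unique continuation. This is a contradiction.
\end{proof}

\begin{The}\label{thm:main}
Let $W\subset\R^3$ be a convex domain with smooth boundary. Let $f\colon\Sigma\to W$ be a stable CMC immersion with free boundary of a compact, connected, oriented surface with $\bd\ne\emptyset$. Then $\Sigma$ is a disc or an annulus.
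\end{The}

\begin{proof}
We must show that $b_1(\Sigma)=1-\chi(\Sigma)\le1$. If $\A=0$, this is Lemma~\ref{lem:Azero}. If $\A\ne0$, then Lemma~\ref{lem:Epos} and Theorem~\ref{thm:K} give $K(\alpha)\ge E(\alpha)>0$ for all $\alpha\ne0$. The linear form $m\colon\Harm\to\R$ is therefore injective, and $\dim\Harm\le1$.
\end{proof}

\section{Stable annuli in strictly convex bodies}\label{sec:annuli}

A short cylinder between two parallel planes is only weakly stable, because it can slide sideways. We replace it by a piece of a nearby unduloid, held between two flat cones. If the piece extends far enough beyond an inflection circle, the sliding modes become strictly stable.

\subsection{The surfaces}
We use cylindrical coordinates $(\varrho,\theta,z)$. The surface of revolution $\varrho=\rho(z)$, with its inward normal, has mean curvature $H=\frac12$ if and only if
\[
\rho''=\frac{1+\rho'^2}{\rho}-(1+\rho'^2)^{3/2}.
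\]
For small $a>0$, let $\rho$ be the solution with $\rho(0)=1-a$ and $\rho'(0)=0$. By smooth dependence on the initial data,
\begin{equation}\label{eq:rho}
\rho(z)=1-a\cos z+O(a^2)
\end{equation}
in $C^2$ on compact intervals. Fix
\[
z_-=-\tfrac{\pi}{12},\qquad z_+=\tfrac{3\pi}4,\qquad L=z_+-z_-=\tfrac{5\pi}6,
\]
and let $\Sigma_a$ be the embedded annulus $\{\varrho=\rho(z),\ z_-\le z\le z_+\}$. Let
\[
Q_0(\varphi)=\int_{\Sigma_a}\bigl(|d\varphi|^2-|S|^2\varphi^2\bigr)
\]
be its index form without the boundary term.

\begin{Pro}\label{pro:coercive}
For each sufficiently small $a>0$ there is $\delta>0$ such that $Q_0(\varphi)\ge\delta\,\|\varphi\|^2_{H^1}$ for all $\varphi\in H^1(\Sigma_a)$ of mean zero.
\end{Pro}

\begin{proof}
The form $Q_0$ splits orthogonally over the Fourier modes $e^{in\theta}$, and the constraint concerns only the mode $n=0$.

As $a\to0$, the area element and the coefficients of $Q_0$ converge uniformly to those of the unit cylinder, whose form is
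\[
\iint(\varphi_z^2+\varphi_\theta^2-\varphi^2)\,dz\,d\theta .
\]
This form is coercive on the sum of the modes $|n|\ge2$. It is also coercive on functions of $z$ with mean zero, because $(\pi/L)^2>1$. Both properties persist for small $a$.

It remains to treat $|n|=1$, and by rotational symmetry it suffices to consider multiples of $\cos\theta$. Put $v=(1+\rho'^2)^{-1/2}$. The function $v\cos\theta$ is, up to sign, a horizontal component of $N$, so it is a Jacobi field. Write $\varphi=v\,\chi(z)\cos\theta$, and let $s$ be the arclength of the meridian. Integration by parts gives
\begin{equation}\label{eq:ground}
\tfrac1\pi\,Q_0(\varphi)=\int v^2\chi_s^2\,\rho\,ds+\Bigl[\rho\,v\,v_s\,\chi^2\Bigr]_{z_-}^{z_+}.
\end{equation}
By \eqref{eq:rho},
\[
\rho\,v\,v_s=-\rho\,\rho'\rho''v^5=-\tfrac{a^2}2\sin(2z)+O(a^3).
\]
We have $\sin(2z_+)=-1$ and $\sin(2z_-)=-\frac12$. With $\chi_\pm=\chi(z_\pm)$, the boundary term in \eqref{eq:ground} is therefore
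\[
\bigl(\tfrac{a^2}2+O(a^3)\bigr)\chi_+^2-\bigl(\tfrac{a^2}4+O(a^3)\bigr)\chi_-^2 .
\]
Moreover,
\[
\chi_-^2\le\tfrac32\chi_+^2+3(\chi_+-\chi_-)^2\le\tfrac32\chi_+^2+3L\int_{z_-}^{z_+}\chi'^2\,dz .
\]
Hence
\[
\tfrac1\pi\,Q_0(\varphi)\ge\bigl(1-O(a)\bigr)\int_{z_-}^{z_+}\chi'^2\,dz+\bigl(\tfrac{a^2}8-O(a^3)\bigr)\chi_+^2 .
\]
For fixed small $a>0$, the right-hand side controls $\|\varphi\|_{H^1}^2$.
\end{proof}

\subsection{The containers}

\begin{The}\label{thm:annuli}
There exist smooth, bounded, strictly convex bodies of revolution $W\subset\R^3$ that contain an embedded, strictly stable CMC annulus with free boundary.
\end{The}

\begin{proof}
Fix a small $a>0$ as in Proposition~\ref{pro:coercive}. By Lemma~\ref{lem:body} in the appendix, for every small $\varepsilon>0$ there is such a body $W$ in which $\Sigma_a$ is a free boundary surface with $q=2\varepsilon$ on $\bd_a$. The index form is then
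\[
Q(\varphi)=Q_0(\varphi)-2\varepsilon\int_{\bd_a}\varphi^2 .
\]
By Proposition~\ref{pro:coercive} and the trace inequality, $Q$ is positive definite on functions of mean zero once $\varepsilon$ is small enough.
\end{proof}

\begin{Rem}
These examples show that the term $K$ in Theorem~\ref{thm:K} cannot be dropped. On $\Sigma_a$, the space $\Harm$ is spanned by a form $\alpha=dz+O(a)$. With $\gamma=2\pi a(\cos z_--\cos z_+)$, one finds
\[
\A=\gamma\,e_3+O(a^2),\qquad m(\alpha)=\gamma+O(a^2),\qquad P(\alpha)=2\pi L\,e_3+O(a).
\]
Thus $K(\alpha)=4\pi L+O(a)$, whereas $E(\alpha)=2\pi L+O(a+\varepsilon)$.
\end{Rem}

\section{The isoperimetric problem in convex bodies}\label{sec:iso}

An \emph{isoperimetric surface} in a bounded domain $W$ is the relative boundary of a region that minimizes relative perimeter for its volume. Ros \cite{Ros05,Ros08} proposed the following.

\begin{Con}\label{con:ros}
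Isoperimetric surfaces in a strictly convex body of $\R^3$ are discs.
\end{Con}

If $\partial W$ is smooth, an isoperimetric surface is a stable embedded CMC surface which is smooth up to its free boundary \cite{GMT,Gr}. It has no closed component, since such a component could be translated until it touches $\partial W$ or the rest of the surface, contradicting regularity. In a strictly convex body it is connected \cite{SZ}.

\begin{Cor}\label{cor:iso}
Let $W\subset\R^3$ be a smooth bounded convex body. Then every component of an isoperimetric surface $\Sigma\subset W$ is a disc or an annulus. If $W$ is strictly convex and $\Sigma$ is an annulus, then $H\ne0$, and no Euclidean isometry preserving $\Sigma$ exchanges its two boundary curves.
\end{Cor}

\begin{proof}
Each component is stable, so the first statement follows from Theorem~\ref{thm:main}.

Now let $W$ be strictly convex, let $\Sigma$ be an annulus, and let $\alpha$ span $\Harm$. If $H=0$, then \eqref{eq:JX} and the boundary computation in Proposition~\ref{pro:ros} give
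\[
Q(X_{*\alpha})=-\int_{\bd}(k+q)|\alpha|^2<0,
\]
which contradicts stability; this observation is due to Ros \cite{Ros08}. So $H\ne0$, and every isometry preserving $\Sigma$ preserves $\sigma$.

The form $\alpha$ is the differential of a harmonic function which is constant on each boundary curve. An isometry exchanging these curves would therefore send $\alpha$ to $-\alpha$, and force $m(\alpha)=0$. This contradicts $K(\alpha)\ge E(\alpha)>0$.
\end{proof}

Conjecture~\ref{con:ros} thus remains open only for annuli. By Theorem~\ref{thm:annuli}, it becomes false if ``isoperimetric'' is replaced by ``strictly stable''. Any proof must therefore use more than the second variation. We do not claim that the annuli $\Sigma_a$ are isoperimetric.

\appendix
\section{Construction of the convex bodies}\label{app:body}

\begin{Lem}\label{lem:body}
Fix a small $a>0$. For every sufficiently small $\varepsilon>0$ there is a smooth, bounded, strictly convex body of revolution $W$ with the following properties. The interior of $\Sigma_a$ lies in the interior of $W$, the surface $\Sigma_a$ meets $\partial W$ orthogonally along $\bd_a$, and $q=2\varepsilon$ on $\bd_a$.
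\end{Lem}

\begin{proof}
We work in a meridian plane with coordinates $p=(x,z)$. The profile of $\Sigma_a$ is the arc $C=\{(\rho(z),z)\mid z_-\le z\le z_+\}$. Its endpoints and outward unit tangents are
\[
p_\pm=(\rho(z_\pm),z_\pm),\qquad
\nu_\pm=\pm\frac{(\rho'(z_\pm),1)}{\sqrt{1+\rho'(z_\pm)^2}} .
\]
By \eqref{eq:rho} we have $\rho'(z_+)>0>\rho'(z_-)$, so both $\nu_\pm$ have positive $x$-component. Define
\[
g_\pm(p)=\langle p-p_\pm,\nu_\pm\rangle+\varepsilon|p-p_\pm|^2,\qquad
\hat g_\pm(x,z)=g_\pm(-x,z).
\]
For small $a$ we have $\langle p-p_\pm,\nu_\pm\rangle\le-\frac12|z-z_\pm|$ on $C$. Hence, for small $\varepsilon$, the function $g_\pm$ is negative on $C\setminus\{p_\pm\}$, and $\hat g_\pm$ is negative on all of $C$.

We now take a regularized maximum of these four functions. Let $\mu$ be a smooth even probability density supported in $[-1,1]$, and for $\eta>0$ put
\[
M_\eta(t_1,\dots,t_4)=\int_{\R^4}\max_j\,(t_j+\eta s_j)\prod_j\mu(s_j)\,ds .
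\]
The function $M_\eta$ is smooth, convex, symmetric and nondecreasing in each variable, and its partial derivatives add up to $1$. It is at most $\max_jt_j+\eta$, and it equals $t_j$ whenever $t_j$ exceeds the other variables by $2\eta$. Set
\[
G=M_\eta(g_+,g_-,\hat g_+,\hat g_-).
\]
Then $G$ is smooth and even in $x$, and $\operatorname{Hess}G\ge2\varepsilon\Id$. For small $\eta$ we have $G=g_\pm$ near $p_\pm$, and $G<0$ on $C\setminus\{p_+,p_-\}$.

The set $\{G\le0\}$ is therefore compact and symmetric about the $z$-axis, and its boundary is a smooth curve of positive curvature. At $p_\pm$ this curve has outward normal $\nu_\pm$ and curvature $2\varepsilon$. Rotation about the axis gives a smooth body $W$ whose principal curvatures are both positive. Along $\bd_a$ the normal $N$ is tangent to the meridian of $\partial W$, so $q=2\varepsilon$.
\end{proof}

\end{document}
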